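\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\numberwithin{equation}{section}

\begin{document}
\title[A non-reflexive mean ergodic space]{On operators on a non-reflexive mean ergodic Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable non-reflexive Banach space on which every power-bounded operator is mean ergodic. This answers the power-bounded form of Sucheston's question in the negative. The space has codimension one in its bidual, and it can be chosen so that every power-bounded operator on it is even uniformly ergodic.
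\end{abstract}

\maketitle

\section{Basic terminology and notation}

Banach spaces are real (for complex scalars see Remark \ref{complex}), subspaces are closed, operators are linear and bounded, and $\N=\{1,2,\ldots\}$. The closed unit ball of $E$ is $B_E$. We regard $E$ as a subspace of $E^{**}$. For a subspace $F\subset E$, its weak$^*$ closure in $E^{**}$ is $F^{\perp\perp}$, and $F^{\perp\perp}\cap E=F$. The space $E$ is \emph{quasi-reflexive of order $n$} if $\dim E^{**}/E=n$.

For an operator $T$ on $E$, we let $Q(T)$ be the operator that $T^{**}$ induces on $E^{**}/E$. The map $Q$ is a unital algebra homomorphism, and $Q(T)=0$ exactly when $T$ is weakly compact.

An operator $T$ is \emph{power-bounded} if $\sup_m\|T^m\|<\infty$. It is \emph{mean ergodic} if the averages
\[A_m(T)=\frac1m\sum_{k=0}^{m-1}T^k\]
converge strongly, and \emph{uniformly ergodic} if they converge in operator norm. A Banach space is called mean ergodic if all power-bounded operators on it are mean ergodic.

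An infinite dimensional space is \emph{hereditarily indecomposable} (H.I.) if the unit spheres of any two of its infinite dimensional subspaces are at distance zero. An operator is \emph{strictly singular} if it is bounded below on no infinite dimensional subspace. We use the following facts from \cite[\S 2.c]{LT}. Strictly singular operators form an operator ideal. The sum of an invertible operator and a strictly singular one is Fredholm of index zero. An operator that is bounded below on no subspace of finite codimension has restrictions of arbitrarily small norm to infinite dimensional subspaces.

The James space $J$ consists of the sequences $y\in c_0$ for which
\[\|y\|_J=\sup_{p_0<\cdots<p_m}\Big(\sum_{i=1}^m|y(p_i)-y(p_{i-1})|^2\Big)^{1/2}<\infty.\]
We write $\delta_m(y)=y(m)$, and $s_n\in J$ is the characteristic function of $\{1,\ldots,n\}$. By \cite{James}, $J$ is quasi-reflexive of order one, the unit vectors form a basis of $J$, and $(s_n)$ converges weak$^*$ to an element of $J^{**}\setminus J$.

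A \emph{regular sum} of Banach spaces $Z_1,Z_2,\ldots$ is a Banach space $\mathfrak X$ with a bimonotone, shrinking and boundedly complete Schauder decomposition whose $k$-th summand is isometrically $Z_k$. Here shrinking means that the functionals depending on finitely many coordinates are dense in $\mathfrak X^*$. Boundedly complete means that a series $\sum_k z_k$, $z_k\in Z_k$, converges whenever its partial sums are bounded. The $\ell_2$-sum is an example. A \emph{block sequence} in $\mathfrak X$ is a sequence of non-zero vectors supported on successive finite intervals of coordinates.

\section{Introduction}

Reflexive spaces are mean ergodic, as E. R. Lorch proved in 1939 \cite{Lorch}. In 1976, L. Sucheston \cite{Su} asked about the converse. In its isomorphic form, see \cite{FLW1}, the problem reads as follows.

\begin{question}
Suppose that every power-bounded operator on a Banach space $X$ is mean ergodic. Must $X$ be reflexive?
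\end{question}

The answer is affirmative when the space has enough structure. In 1997, E. Yu. Emel'yanov \cite{Em} proved this for Banach lattices. In 2001, V. P. Fonf, M. Lin and P. Wojtaszczyk \cite{FLW1} proved it for spaces with a Schauder basis, and deduced that a space is reflexive if all of its subspaces are mean ergodic. They also showed that a space with a basis on which every power-bounded operator is uniformly ergodic has finite dimension. For spaces with a basis, reflexivity was later characterized through bounded $C_0$-semigroups \cite{Mu} and through the solvability of Poisson's equation \cite{FLW3}.

Sucheston had phrased his hypothesis for contractions. That version depends on the norm, and in 2010 Fonf, Lin and Wojtaszczyk \cite{FLW2} refuted it: every separable space that is quasi-reflexive of order one has an equivalent norm in which all contractions are mean ergodic. This is the closest earlier result that we know. It leaves the Question open, because an operator is power-bounded as soon as it is a contraction for \emph{some} equivalent norm. For instance, it applies to $J$, which is not mean ergodic by \cite{FLW1}.

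A counterexample therefore requires control of all operators. Control of this kind appears in the work of L. Candido \cite{Ca} on the spaces $C_0(\alpha\times L)$, which builds on \cite{CK} and \cite{KZ}. There, the $\clubsuit$-principle provides a \emph{collapsed} space $L$, in which every uncountable family of disjoint pairs of points accumulates on the diagonal. The diagonal coefficients of an operator then cannot stay apart at the two members of the pairs, so they are constant off a countable set \cite[Proposition 4.4]{Ca}. These constants describe the operator modulo an ideal.

Our argument resembles this one, but takes place in a separable space, with no additional axioms. Each of our pairs consists of a vector from $J$ and a vector from a Hilbert space. On the first kind of vector, the diagonal of $T$ detects the scalar $Q(T)$. On the second kind, it detects a trace that is continuous under bounded strong convergence. Collapsing the pairs makes these two numbers equal, and we obtain:

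\begin{theorem}\label{main1}
There are a separable Banach space $X$, quasi-reflexive of order one, and sequences $(x_i)$ in $X$ and $(x_i^*)$ in $X^*$ with $\sum_i\|x_i\|\|x_i^*\|<\infty$, such that every operator $T$ on $X$ has the form
\[T=\Big(\sum_{i=1}^\infty x_i^*(Tx_i)\Big)I+S\]
with $S$ weakly compact. One can take $X$ to be H.I., in which case every weakly compact operator on $X$ is strictly singular.
\end{theorem}

On any quasi-reflexive space of order one, every operator is a scalar plus a weakly compact operator. The content of the theorem is the formula for the scalar, and this formula is enough to answer the Question.

\begin{theorem}\label{main2}
Let $X$ be as in the first assertion of Theorem \ref{main1}, let $n\in\N$ and let $R$ be reflexive. Then the non-reflexive space $E=X^n\oplus R$ is mean ergodic.
\end{theorem}

The characterizations in \cite{Mu} and \cite{FLW3} also fail without a basis.

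\begin{corollary}\label{main3}
Let $E$ be as in Theorem \ref{main2}.
\begin{itemize}
\item[(a)] For every bounded $C_0$-semigroup $(T_s)$ on $E$, the averages $\frac1t\int_0^tT_s\,ds$ converge strongly as $t\to\infty$.
\item[(b)] If $T$ is power-bounded on $E$ and $\sup_m\|\sum_{k<m}T^ky\|<\infty$, then $y=x-Tx$ for some $x\in E$.
\end{itemize}
\end{corollary}

The H.I. version of the space shows that even convergence of all the averages in operator norm does not imply reflexivity.

\begin{theorem}\label{main4}
Let $X$ be an H.I. space as in Theorem \ref{main1} and let $n\in\N$. Then every power-bounded operator on $X^n$ is uniformly ergodic, and every $C_0$-semigroup on $X^n$ has a bounded generator.
\end{theorem}

The last property was established by H. P. Lotz \cite{Lotz} for Grothendieck spaces with the Dunford--Pettis property. It fails in all non-separable weakly compactly generated spaces \cite{ABBB}.

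Several classical tools enter the construction. The task of $\clubsuit$, which is to anticipate every large family of pairs, is performed by the coding of B. Maurey and H. P. Rosenthal \cite{MR}. W. T. Gowers and B. Maurey \cite{GM} used such a coding to control operators. The telescoping series of normalized traces is the method of P. Enflo \cite{Enflo}, see also \cite{Davie}. The norm comes from the interpolation scheme of \cite{DFJP} and its H.I. variant \cite{AF}. Quasi-reflexive H.I. spaces were constructed in \cite{AT}, and hereditary indecomposability was combined with the failure of the approximation property in \cite{AKP} to exclude Schauder decompositions. The only advanced result that we use without proof is Theorem \ref{AFsum}, and it is not needed for Theorem \ref{main2} or Corollary \ref{main3}.

Section \ref{space} defines $X$ and identifies its bidual. Section \ref{oper} contains the collapsing argument and the proof of Theorem \ref{main1}. The ergodic theorems are derived in Section \ref{erg}.

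\section{The space $X$}
\label{space}

Let $e_0,e_1$ be the standard basis of the Euclidean plane. Let $H_n=(\R^2)^{\otimes n}$ carry its usual inner product, and put
\[H=\Big(\bigoplus_{n\in\N}H_n\Big)_{\ell_2},\qquad Z=J\oplus_2H.\]
For a word $\gamma\in\{0,1\}^n$ we write $|\gamma|=n$ and $e_\gamma=e_{\gamma_1}\otimes\cdots\otimes e_{\gamma_n}$. These vectors form an orthonormal basis of $H$. For $h\in H$ and $z\in Z$, $\langle h,z\rangle$ is the inner product of $h$ with the $H$-component of $z$, and $e_\gamma^*=\langle e_\gamma,\cdot\rangle$. The functionals $\delta_m$ act on the $J$-component.

We need two estimates in $Z$. First,
\begin{equation}\label{upper}
\Big\|\sum_iz_i\Big\|_Z^2\le2\sum_i\|z_i\|_Z^2\quad\text{if the $z_i$ have disjoint supports},
\end{equation}
because at most two of the $z_i$ contribute to any one increment of the $J$-component.

Second, call a finite sum $f=\sum_lc_l\varphi_l$ \emph{elementary} if each $\varphi_l$ is either $\delta_q-\delta_t$ with $q<t$, or $e_\gamma^*$, where the intervals $[q,t)$ are pairwise disjoint and the words $\gamma$ are distinct. For such $f$, the Cauchy--Schwarz inequality gives
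\begin{equation}\label{elem}
\|f\|_{Z^*}\le\|c\|_2.
\end{equation}

The space $X$ is built from two families of vectors in $Z$. The first family produces the collapse.

\begin{definition}
An \emph{atom} is a tuple $a=(p,q,r,t,\gamma)$, where $p,q,r,t\in\N$, $\gamma$ is a word, and $p<q<r<t<|\gamma|$. We set
\[v_a=(s_r-s_p)+e_\gamma,\qquad v_a^*=(\delta_q-\delta_t)-e_\gamma^*.\]
For another atom $a'=(p',q',r',t',\gamma')$, we write $a<a'$ if $|\gamma|<p'$. A \emph{chain} is a non-empty finite set $b=\{a_1<\cdots<a_w\}$ of atoms, and
\[v_b=|b|^{-1/2}\sum_{a\in b}v_a,\qquad v_b^*=|b|^{-1/2}\sum_{a\in b}v_a^*.\]

Fix an injection $\kappa$ from the countable set of finite sequences of chains, including the empty one, into $\{4^{m^2}:m\in\N\}$. A sequence of chains $\mathbf b=(b_1,\ldots,b_d)$ is \emph{special} if the atoms of each chain precede those of the next, and
\[|b_i|=\kappa(b_1,\ldots,b_{i-1})\qquad(1\le i\le d).\]
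For such a sequence we put $v_{\mathbf b}=\sum_iv_{b_i}$ and $v_{\mathbf b}^*=\sum_iv_{b_i}^*$.
\end{definition}

Since $\|v_a\|_Z^2=3$, it follows from (\ref{upper}) and (\ref{elem}) that a special sequence of length $d$ satisfies
\begin{equation}\label{base}
\|v_{\mathbf b}\|_Z\le3\sqrt d,\qquad\|v_{\mathbf b}^*\|_{Z^*}\le3\sqrt d.
\end{equation}

\begin{proposition}\label{coding}
For any special sequences $\mathbf b$ and $\mathbf b'$ we have $|v_{\mathbf b}^*(v_{\mathbf b'})|\le3$.
\end{proposition}
\begin{proof}
We have $v_a^*(v_{a'})=0$ if $a=a'$, $a<a'$ or $a'<a$. Hence $v_b^*(v_b)=0$ for every chain $b$.

Let $b,b'$ be chains of sizes $w,w'$. The $J$-component $y$ of $\sum_{a\in b'}v_a$ is the characteristic function of a union of $w'$ intervals. The atoms of $b$ give $w$ disjoint intervals $[q,t)$. Among the corresponding numbers $y(q)-y(t)\in\{-1,0,1\}$, at most $\min(w,w')$ equal $1$ and at most $\min(w,w')$ equal $-1$. The two chains also share at most $\min(w,w')$ words. Therefore
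\begin{equation}\label{weights}
|v_b^*(v_{b'})|\le2\sqrt{\min(w,w')/\max(w,w')}.
\end{equation}

Now expand $v_{\mathbf b}^*(v_{\mathbf b'})=\sum_{i,l}v_{b_i}^*(v_{b_l'})$. If $|b_i|=|b_l'|$, then $i=l$ and the two sequences agree before this index, since $\kappa$ is injective. Such a term vanishes unless $i$ is the first index at which the sequences differ. So these terms contribute at most $2$ in absolute value.

The sizes of the chains within a special sequence are distinct. By (\ref{weights}), the remaining terms contribute at most
\[\sum_{m\ne m'}2\cdot2^{-|m^2-m'^2|}\le4\sum_{m\ge2}(m-1)2^{-(2m-1)}=\frac89.\qedhere\]
\end{proof}

The second family ties the trace on $H_n$ to the trace on $H_{n+1}$. For $k=0,\ldots,8$, let $\mathcal B_k$ be the basis $\{e_0,e_1\}$ rotated through the angle $k\pi/18$. Let $\mathcal B_k^n$ be the orthonormal basis of $H_n$ formed by the $n$-fold tensor products of members of $\mathcal B_k$. With $\rho=\cos(\pi/18)\in(\frac12,1)$ we have
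\begin{equation}\label{incoh}
|\langle g,g'\rangle|\le\rho^n\qquad(g\in\mathcal B_k^n,\ g'\in\mathcal B_{k'}^n,\ k\ne k').
\end{equation}
For each $n$, fix a bijection $k_n$ from $\{0,1\}\times\{-1,1\}$ onto $\{1,2,3,4\}$ if $n$ is odd, and onto $\{5,6,7,8\}$ if $n$ is even.

\begin{definition}
A \emph{link of level $n$} is a triple $\ell=(i,\sigma,g)$ with $i\in\{0,1\}$, $\sigma\in\{-1,1\}$ and $g\in\mathcal B^n_{k_n(i,\sigma)}$. The set of these $2^{n+2}$ links is denoted by $\Lambda_n$. We put
\[u_\ell=g+\sigma\,g\otimes e_i,\qquad u_\ell^*=\langle g-\sigma\,g\otimes e_i,\cdot\rangle.\]
\end{definition}

Let $W\subset Z$ be the closed absolutely convex hull of all the vectors
\begin{equation}\label{gens}
s_n,\qquad e_\gamma,\qquad n^{-1}u_\ell\ \ (\ell\in\Lambda_n),\qquad d^{-2/3}v_{\mathbf b}\ \ (\mathbf b\text{ special of length }d).
\end{equation}
By (\ref{base}), $W\subset3B_Z$.

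\begin{proposition}\label{polar}
If $\mathbf b$ is special, then $\sup_W|v_{\mathbf b}^*|\le3$. If $\ell\in\Lambda_n$, then $\sup_W|u_\ell^*|\le2\rho^n$.
\end{proposition}
\begin{proof}
It suffices to test the vectors (\ref{gens}). The atoms of a special sequence occur with coefficients in $[0,1]$, their intervals $[q,t)$ are disjoint, and their words have distinct lengths. Thus $|v_{\mathbf b}^*|$ is at most $1$ at each $s_n$ and each $e_\gamma$, and at most $2$ at each $u_\ell$. Proposition \ref{coding} completes the first assertion.

Let $\ell=(i,\sigma,g)\in\Lambda_n$. The functional $u_\ell^*$ vanishes on $J$, and on $H_m$ for $m\notin\{n,n+1\}$. Since $k_n(i,\sigma)\neq0$, (\ref{incoh}) gives $|u_\ell^*(e_\gamma)|\le\rho^n$ for all $\gamma$. Consequently $|u_\ell^*(v_{\mathbf b})|\le2\rho^n$ for every special $\mathbf b$.

It remains to consider $u_{\ell'}$, where $\ell'=(i',\sigma',g')\in\Lambda_m$ and $|m-n|\le1$. If $m=n$ and $(i',\sigma')=(i,\sigma)$, then
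\[u_\ell^*(u_{\ell'})=(1-\sigma^2)\langle g,g'\rangle=0.\]
In every other case, $g$ and $g'$ are tensor products from different bases $\mathcal B_k$. Then $|u_\ell^*(u_{\ell'})|$ is bounded by $2\rho^n$ if $m=n$, by $\rho^n$ if $m=n+1$, and by $\rho^{n-1}\le2\rho^n$ if $m=n-1$.
\end{proof}

For $k\in\N$, let $\|\cdot\|_k$ be the Minkowski functional of $2^kW+2^{-k}B_Z$. It is an equivalent norm on $Z$, and we put $Z_k=(Z,\|\cdot\|_k)$. Fix any regular sum $\mathfrak X$ of the spaces $Z_k$ and define
\[X=\{z\in Z:(z,z,\ldots)\in\mathfrak X\},\qquad\|z\|_X=\|(z,z,\ldots)\|_{\mathfrak X}.\]
Thus $X$ is a closed subspace of the separable space $\mathfrak X$, and
\begin{equation}\label{sandwich}
\sup_k\|z\|_k\le\|z\|_X\le\sum_k\|z\|_k.
\end{equation}
In particular, $W\subset B_X$ and the inclusion $j:X\to Z$ is bounded. We regard functionals on $Z$ as functionals on $X$.

\begin{proposition}\label{interp}
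Let $f\in Z^*$ and $0<\alpha\le\beta$. If $\sup_W|f|\le\alpha$ and $\|f\|_{Z^*}\le\beta$, then $\|f\|_{X^*}\le3\sqrt{\alpha\beta}$. Consequently, for $\mathbf b$ special of length $d$ and for $\ell\in\Lambda_n$,
\begin{align}
\|v_{\mathbf b}\|_X&\le d^{2/3},&\|v_{\mathbf b}^*\|_{X^*}&\le9d^{1/4},\label{specialnorm}\\
\|u_\ell\|_X&\le n,&\|u_\ell^*\|_{X^*}&\le6\rho^{n/2}.\label{linknorm}
\end{align}
\end{proposition}
\begin{proof}
By (\ref{sandwich}), $\|f\|_{X^*}\le2^k\alpha+2^{-k}\beta$ for every $k\in\N$. Choose $k$ with $\sqrt{\beta/\alpha}\le2^k\le2\sqrt{\beta/\alpha}$. The estimates for the functionals now follow from Proposition \ref{polar}, with $(\alpha,\beta)=(3,3\sqrt d)$ and $(\alpha,\beta)=(2\rho^n,2)$. The estimates for the vectors follow from $W\subset B_X$.
\end{proof}

\begin{proposition}\label{bidual}
The following statements hold.
\begin{itemize}
\item[(a)] A bounded sequence in $X$ that is weakly null in $Z$ is weakly null in $X$.
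\item[(b)] The sequence $(s_n)$ converges weak$^*$ to some $\xi\in X^{**}\setminus X$, and $X^{**}=X\oplus\R\xi$.
\end{itemize}
\end{proposition}
\begin{proof}
We argue as in \cite{DFJP}. Let $\zeta\in X^{**}\subset\mathfrak X^{**}$. Every coordinate of $\zeta$ equals $j^{**}\zeta$. As the decomposition is shrinking, $j^{**}$ is injective. Hence $j^*Z^*$ is norm dense in $X^*$. This proves (a), and shows that the bounded sequence $(s_n)$ has a weak$^*$ limit $\xi\in X^{**}$. We have $j^{**}\xi\notin Z$, so $\xi\notin X$.

Suppose that $j^{**}\zeta=z\in Z$. The vectors $(z,\ldots,z,0,0,\ldots)$ are the images of $\zeta$ under the second adjoints of the partial sum projections, so they are bounded in $\mathfrak X$. Bounded completeness gives $z\in X$, and then $\zeta=z$ by injectivity. Thus $j^{**}$ induces an injection of $X^{**}/X$ into the one-dimensional space $Z^{**}/Z$.
\end{proof}

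The rest of this section serves only to make $X$ hereditarily indecomposable. A reader interested only in Theorem \ref{main2} may take $\mathfrak X$ to be the $\ell_2$-sum and pass to Section \ref{oper}.

\begin{proposition}\label{thin}
The inclusion $j:X\to Z$ is strictly singular.
\end{proposition}
\begin{proof}
For a finite scalar sequence $c$, put
\[N(c)=\max_{A\ne\emptyset}|A|^{-1/2}\sum_{l\in A}|c_l|.\]
We first show that, for every $\eta\in(0,1)$, there is $\theta>0$ such that each elementary $f=\sum_lc_l\varphi_l$ satisfies
\begin{equation}\label{small}
\|c\|_2\le1\ \text{ and }\ N(c)\le\theta\quad\Longrightarrow\quad\|f\|_{X^*}\le3\sqrt\eta.
\end{equation}

We have $|f(s_n)|\le N(c)$ and $|f(e_\gamma)|\le N(c)$. If $b$ is a chain of size $w$, then at most $3w$ of the numbers $\varphi_l(v_b)$ are non-zero, and each has modulus at most $w^{-1/2}$. So $|f(v_b)|\le2N(c)$. For $\mathbf b$ special of length $d$, this and (\ref{base}) yield
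\[|f(d^{-2/3}v_{\mathbf b})|\le\min\{2d^{1/3}N(c),\,3d^{-1/6}\}.\]
All but finitely many of the vectors $n^{-1}u_\ell$ have $Z$-norm at most $\eta$, and each of the others is a finite combination of the $e_\gamma$. Hence $\sup_W|f|\le\eta$ if $\theta$ is small enough. Proposition \ref{interp} now gives (\ref{small}).

Suppose that $\|y\|_X\le M\|y\|_Z$ on an infinite dimensional subspace $Y$ of $X$. Fix $\eta\in(0,1)$ with $6M\sqrt\eta<\frac12$, and let $\theta$ be as in (\ref{small}). A gliding hump argument gives unit vectors $z_i\in Z$ and integers $1\le n_i<n_i'<n_{i+1}-1$ such that
\[\sum_i\operatorname{dist}_Z(z_i,Y)<\tfrac12\]
and $z_i$ involves only coordinates of $J$ and summands of $H$ with indices in $(n_i,n_i']$. By the definition of the norm, there is an elementary $f_i$ with $f_i(z_i)=1$, whose coefficients have $\ell_2$-norm one, and which involves only indices in $[n_i,n_i'+1]$. Finite linear combinations of the $f_i$ are elementary, and $f_i(z_l)=0$ for $i\ne l$.

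Choose $m\in\N$ with $2/\sqrt m\le\theta$. For a non-empty finite $D_h\subset\N$, let $c^h$ be the coefficient sequence of $|D_h|^{-1/2}\sum_{i\in D_h}f_i$, and let $L_h\ge|D_h|$ be its length. Choose disjoint sets $D_1,\ldots,D_m$ recursively so that $|D_{h+1}|\ge m^4L_h$. For any set $A$ of at most $w$ indices,
\[w^{-1/2}\sum_{l\in A}|c_l^h|\le\min\big\{1,\ (w/|D_h|)^{1/2},\ (L_h/w)^{1/2}\big\}.\]
The right side exceeds $1/m$ only if $|D_h|/m^2<w<m^2L_h$. For a given $w$, this happens for at most one $h$. So the concatenation of $c^1,\ldots,c^m$ has $N$-value at most $2$. Put
\[f=\frac1{\sqrt m}\sum_{h=1}^m|D_h|^{-1/2}\sum_{i\in D_h}f_i,\qquad z=\frac1{\sqrt m}\sum_{h=1}^m|D_h|^{-1/2}\sum_{i\in D_h}z_i.\]
Then $f$ satisfies the hypothesis of (\ref{small}) and $f(z)=1$. By (\ref{upper}), $\|z\|_Z\le\sqrt2$. Take $y\in Y$ with $\|y-z\|_Z<\frac12$. Then $\|y\|_X\le2M$, and we reach the contradiction
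\[\tfrac12\le f(y)\le6M\sqrt\eta<\tfrac12.\qedhere\]
\end{proof}

We quote the following theorem of S. A. Argyros and V. Felouzis \cite{AF}; see also \cite{AT} and \cite{AR}.

\begin{theorem}\label{AFsum}
Every sequence of separable Banach spaces has a regular sum in which the closed linear span of each block sequence is H.I.
\end{theorem}

\begin{proposition}\label{HI}
If $\mathfrak X$ is given by Theorem \ref{AFsum}, then $X$ is H.I.
\end{proposition}
\begin{proof}
Let $Y_1,Y_2$ be infinite dimensional subspaces of $X$. By Proposition \ref{thin}, each contains unit vectors of arbitrarily small $Z$-norm. Any prescribed finite set of coordinates of such a vector in $\mathfrak X$ can therefore be made arbitrarily small. So we can choose unit vectors $y_1,y_2,\ldots$, alternately from $Y_1$ and $Y_2$, which are as close as we wish to a block sequence. By the principle of small perturbations, their closed span is isomorphic to an H.I. space. Hence the unit spheres of $Y_1$ and $Y_2$ are at distance zero.
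\end{proof}

\section{Operators on $X$}
\label{oper}

Throughout this section $T$ is an arbitrary operator on $X$. By Proposition \ref{bidual}, there is a unique scalar $\chi(T)$ with
\[T^{**}\xi-\chi(T)\xi\in X,\]
and $T-\chi(T)I$ is weakly compact. We begin with the collapsing property. In this argument, arbitrary sequences of atoms play the part of the uncountable families of pairs in \cite{Ca}.

\begin{lemma}\label{collapse}
For every sequence of atoms $a_1<a_2<\cdots$ we have $v_{a_i}^*(Tv_{a_i})\to0$.
\end{lemma}
\begin{proof}
Suppose not. After passing to a subsequence and possibly changing the sign of $T$, there is $\epsilon>0$ with $v_{a_i}^*(Tv_{a_i})\ge\epsilon$ for all $i$.

The sequence $(v_{a_i})$ lies in $3B_X$. It is weakly null in $Z$, since $(s_n)$ is weakly Cauchy, and so it is weakly null in $X$ by Proposition \ref{bidual}. Moreover, $v_{a_i}^*(z)\to0$ for every $z\in Z$. Passing to a further subsequence, we may therefore assume that
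\[\sum_{i\ne l}|v_{a_i}^*(Tv_{a_l})|\le1.\]

Given $d\in\N$, let $b_1$ consist of the first $\kappa(\emptyset)$ of our atoms, let $b_2$ consist of the next $\kappa(b_1)$, and continue up to $b_d$. Then $\mathbf b=(b_1,\ldots,b_d)$ is special. In the expansion of $v_{\mathbf b}^*(Tv_{\mathbf b})$, the diagonal terms of each chain add up to at least $\epsilon$. All the other terms together have modulus at most $1$. By (\ref{specialnorm}),
\[d\epsilon-1\le v_{\mathbf b}^*(Tv_{\mathbf b})\le9d^{11/12}\|T\|,\]
which is false for large $d$.
\end{proof}

\begin{proposition}\label{diagonal}
We have $e_\gamma^*(Te_\gamma)\to\chi(T)$ as $|\gamma|\to\infty$.
\end{proposition}
\begin{proof}
Write $T^{**}\xi=\chi(T)\xi+x$ with $x\in X$. Since $\xi(\delta_q)=1$ for every $q$, for each fixed $p$ we have
\begin{align*}
\lim_{q\to\infty}\lim_{r\to\infty}\lim_{t\to\infty}(\delta_q-\delta_t)\big(T(s_r-s_p)\big)
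&=\lim_{q\to\infty}\big(\chi(T)+\delta_q(x)-\delta_q(Ts_p)\big)\\
&=\chi(T).
\end{align*}

Suppose that, for some $\epsilon>0$, there are arbitrarily long words $\gamma$ with $|e_\gamma^*(Te_\gamma)-\chi(T)|\ge3\epsilon$. Given $p$, choose $q,r,t$ with $p<q<r<t$ and
\[\big|(\delta_q-\delta_t)\big(T(s_r-s_p)\big)-\chi(T)\big|<\epsilon.\]
As $|\gamma|\to\infty$, the vectors $e_\gamma$ tend weakly to zero in $X$, and the functionals $e_\gamma^*$ tend pointwise to zero. So one of the words above satisfies $|\gamma|>t$ and
\[|(\delta_q-\delta_t)(Te_\gamma)|+|e_\gamma^*(T(s_r-s_p))|<\epsilon.\]
The atom $a=(p,q,r,t,\gamma)$ then has $|v_a^*(Tv_a)|>\epsilon$. Since $p$ was arbitrary, we obtain an increasing sequence of such atoms, contrary to Lemma \ref{collapse}.
\end{proof}

The spaces $H_n$ are contained in $X$, so we may define the normalized traces
\[\tau_n(T)=2^{-n}\sum_{|\gamma|=n}e_\gamma^*(Te_\gamma).\]

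\begin{proposition}\label{traces}
For every $n\in\N$,
\[\tau_n(T)-\tau_{n+1}(T)=2^{-n-2}\sum_{\ell\in\Lambda_n}u_\ell^*(Tu_\ell).\]
\end{proposition}
\begin{proof}
Fix $i$ and $\sigma$. For a link $\ell=(i,\sigma,g)$,
\begin{align*}
u_\ell^*(Tu_\ell)={}&\langle g,Tg\rangle-\langle g\otimes e_i,T(g\otimes e_i)\rangle\\
&+\sigma\big(\langle g,T(g\otimes e_i)\rangle-\langle g\otimes e_i,Tg\rangle\big).
\end{align*}
Each of these four terms is a quadratic form in $g\in H_n$. Its sum over an orthonormal basis of $H_n$ does not depend on the basis. Thus, after summing over $g\in\mathcal B^n_{k_n(i,\sigma)}$, the second line cancels between $\sigma=1$ and $\sigma=-1$. Summing the first line over $g$, $\sigma$ and $i$ gives
\[4\cdot2^n\tau_n(T)-2\cdot2^{n+1}\tau_{n+1}(T).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The space $X$ is separable, and it is quasi-reflexive of order one by Proposition \ref{bidual}. Proposition \ref{diagonal} gives $\tau_n(T)\to\chi(T)$. Hence, by Proposition \ref{traces},
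\[\chi(T)=\frac12\sum_{|\gamma|=1}e_\gamma^*(Te_\gamma)-\sum_{n=1}^\infty2^{-n-2}\sum_{\ell\in\Lambda_n}u_\ell^*(Tu_\ell).\]
The vectors and functionals in this formula do not depend on $T$. By (\ref{linknorm}),
\[\sum_{n=1}^\infty2^{-n-2}\sum_{\ell\in\Lambda_n}\|u_\ell\|_X\|u_\ell^*\|_{X^*}\le6\sum_{n=1}^\infty n\rho^{n/2}<\infty.\]
Enumerating the terms proves the first assertion.

By Proposition \ref{HI} we can take $X$ to be H.I. Suppose that a weakly compact operator $S$ on $X$ satisfies $\|Sy\|\ge c\|y\|$, with $c>0$, on an infinite dimensional subspace $Y_1$. No subspace of finite codimension in $X$ is reflexive, so $S$ is bounded below on none of them. Hence $S$ has norm at most $c/2$ on some infinite dimensional subspace $Y_2$. The unit spheres of $Y_1$ and $Y_2$ are then at distance at least $c/(2\|S\|)$, which is impossible.
\end{proof}

\begin{remark}
The formula for $\chi$ shows that the identity of $X$ is not a limit, uniformly on compact sets, of weakly compact operators. In particular, $X$ fails the approximation property and has no basis, in agreement with \cite{FLW1}.
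\end{remark}

\section{The ergodic properties of $X$}
\label{erg}

From now on, $X$ is any space satisfying the first assertion of Theorem \ref{main1}. We write $\chi(T)=\sum_ix_i^*(Tx_i)$ and $E=X^n\oplus R$, with $R$ reflexive. Then $E^{**}/E$ has dimension $n$, and for an operator $T$ on $E$ the matrix of $Q(T)$ is $(\chi(T_{kl}))_{k,l\le n}$. Here $T_{kl}$ are the entries of $T$ between the copies of $X$.

\begin{proposition}\label{continuity}
If a bounded net $(T_\alpha)$ of operators on $E$ converges strongly to $T$, then $Q(T_\alpha)\to Q(T)$.
\end{proposition}
\begin{proof}
Since $\sum_i\|x_i\|\|x_i^*\|<\infty$, the series defining $\chi$ converges uniformly on bounded sets of operators. Each of its terms is strongly continuous.
\end{proof}

\begin{proposition}\label{nets}
Let $(A_\alpha)$ be a bounded net of operators on $E$. Suppose that, for every index $\beta$ and every $x\in E$,
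\[\lim_\alpha\|(I-A_\beta)A_\alpha x\|=\lim_\alpha\|A_\alpha(I-A_\beta)x\|=0.\]
Then $(A_\alpha)$ converges strongly to a projection onto $\bigcap_\beta\ker(I-A_\beta)$.
\end{proposition}
\begin{proof}
Put $F=\bigcap_\beta\ker(I-A_\beta)$, and let $G$ be the closed linear span of the ranges of the operators $I-A_\beta$. Each $A_\alpha$ is the identity on $F$, and $A_\alpha\to0$ pointwise on $G$. Therefore
\[\|f\|\le\sup_\alpha\|A_\alpha\|\,\|f+g\|\qquad(f\in F,\ g\in G).\]
So $E_0=F\oplus G$ is closed, and on $E_0$ the net converges strongly to the projection onto $F$ along $G$. We must prove that $E_0=E$.

Fix an ultrafilter containing the tails of the index set. Let $Ux\in E^{**}$ be the weak$^*$ limit of $(A_\alpha x)$ along it. Then $U:E\to E^{**}$ is an operator, and
\begin{equation}\label{U}
A_\beta^{**}Ux=Ux\ \text{ for all }\beta,\qquad x-Ux\in G^{\perp\perp}.
\end{equation}
If $Ux\in E$, then (\ref{U}) gives $Ux\in F$ and $x-Ux\in G$, so $x\in E_0$. As $E^{**}/E$ has finite dimension, $E_0$ has finite codimension in $E$.

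Let $\Pi$ be a projection of $E$ onto $E_0$. The net $(A_\alpha\Pi)$ converges strongly on all of $E$, to an operator $P$ with range in $F$. Since $I-\Pi$ has finite rank, Proposition \ref{continuity} yields
\[Q(A_\alpha)=Q(A_\alpha\Pi)\longrightarrow Q(P).\]

Now take any $x\in E$ and put $\zeta=Ux$. By (\ref{U}), the class of $\zeta$ in $E^{**}/E$ is fixed by every $Q(A_\alpha)$, and hence by $Q(P)$. This means that $y=\zeta-P^{**}\zeta$ belongs to $E$. We have $A_\beta P=P$ for every $\beta$, so (\ref{U}) gives $A_\beta y=y$. Thus $y\in F$. Finally, $P^{**}\zeta\in F^{\perp\perp}$, and therefore
\[x=(x-\zeta)+y+P^{**}\zeta\in E_0^{\perp\perp}\cap E=E_0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $T$ be power-bounded on $E$ and put $A_m=A_m(T)$. These operators are uniformly bounded and commute. For each $k$ there is a polynomial $p_k$ with $I-A_k=(I-T)p_k(T)$. Hence
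\[\|(I-A_k)A_m\|\le\|p_k(T)\|\,\frac{\|I-T^m\|}m\longrightarrow0\qquad(m\to\infty),\]
and Proposition \ref{nets} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
(a) Let $M=\sup_s\|T_s\|$ and $A_t=\frac1t\int_0^tT_s\,ds$. These operators commute, and $\|(I-T_s)A_t\|\le2Ms/t$. Averaging over $s\in[0,r]$ gives $\|(I-A_r)A_t\|\le Mr/t$, so Proposition \ref{nets} applies.

(b) The operator $S(x,t)=(Tx+ty,t)$ on $E\oplus\R$ is power-bounded, and hence mean ergodic by Theorem \ref{main2}. The limit of $A_m(S)(0,1)$ is a fixed point $(x,1)$ of $S$. Thus $x=Tx+y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Let $E=X^n$, where $X$ is H.I. Every operator $V$ on $E$ differs from the scalar matrix $Q(V)$, acting on $X^n$, by an operator with strictly singular entries. Consequently,
\begin{equation}\label{fredholm}
Q(V)\text{ invertible}\quad\Longrightarrow\quad V\text{ is Fredholm of index zero}.
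\end{equation}

Let $T$ be power-bounded. By Theorem \ref{main2}, the averages $A_m=A_m(T)$ converge strongly to a projection $P$ onto $\ker(I-T)$, and $PT=TP=P$. Put $V=I-T+P$. With $p_m$ as above,
\[V\big(p_m(T)(I-P)+P\big)=I-A_m+P.\]
The right side converges strongly to $I$. By Proposition \ref{continuity}, the matrix $Q(I-A_m+P)$ is invertible for large $m$. Hence so is $Q(V)$.

If $Vx=0$, then $Px=PVx=0$. It follows that $Tx=x$, and so $x=Px=0$. Thus $V$ is injective, and it is invertible by (\ref{fredholm}). Since $(I-P)V=I-T$, we get
\[A_m-P=A_m(I-P)=\frac1m(I-T^m)V^{-1},\]
which tends to zero in norm. So $T$ is uniformly ergodic.

Finally, let $(T_s)$ be any $C_0$-semigroup on $E$, and let $D$ be the domain of its generator. The operators $V_t=\frac1t\int_0^tT_s\,ds$, $0<t\le1$, are uniformly bounded, have range in $D$, and converge strongly to $I$ as $t\to0$. By Proposition \ref{continuity} and (\ref{fredholm}), $V_t$ is Fredholm for small $t$. So $D$ contains a closed subspace of finite codimension, and is therefore closed. As $D$ is dense, $D=E$, and the generator is bounded by the closed graph theorem.
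\end{proof}

\begin{remark}\label{complex}
The complexification of $X$ is a non-reflexive complex Banach space whose underlying real space is isomorphic to $X^2$. Complex linear operators are real linear, so Theorems \ref{main2} and \ref{main4} apply to them. The Question thus has a negative answer over both scalar fields.
\end{remark}

\end{document}
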